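\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{obs}[theorem]{Observation}
\newtheorem{prob}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\gr}{\mathrm{Gr}}
\newcommand{\tc}{\tilde c}
\newcommand{\cP}{\mathcal{P}}

\title{$(1+\eps)$-Approximation of Constrained Spanning Trees\\ in Nearly Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{constrained minimum spanning tree} problem asks for the cheapest spanning tree whose length fits a given budget. The published $(1+\eps)$-approximation schemes either take time exponential in $1/\eps$ [Ravi and Goemans, 1996; Hassin and Levin, 2004], or exceed the budget and take time far from linear in the size of the graph [Papadimitriou and Yannakakis, 2000; Hong, Chung and Park, 2004]. We give a randomized scheme that never exceeds the budget and runs in $\tilde O(m/\eps^{O(1)})$ time\footnote{Here $m$ is the number of edges, $W\ge2$ bounds the integers in the input, and $\tilde O$ hides powers of $\log(mW)$.}. Within the same bound we approximate the whole Pareto set for any constant number of objectives, with no loss in one of them. We first use randomly perturbed greedy forests to reduce the problem to graphs with $(\eps^{-1}\log m)^{O(1)}$ edges. We then solve these exactly, by bit scaling and a reconstruction algorithm for limits of sums of determinants.
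\end{abstract}

\section{Introduction}

In the \emph{constrained minimum spanning tree} problem (CST), each edge $e$ of a connected graph has a cost $c(e)$ and a length $\ell(e)$. Given a budget $L$, we want a spanning tree $T$ with $\ell(T)\le L$ and with $c(T)$ as small as possible. It is one of the basic problems of network design with more than one criterion.

CST contains Knapsack and is NP-hard \cite{AAN82}. A \emph{$(1+\eps)$-approximation algorithm} must return a tree of length at most $L$ and cost at most $(1+\eps)\opt$. It is a \emph{fully polynomial-time approximation scheme (FPTAS)} if its running time is polynomial in the input size and in $1/\eps$.

\begin{table}[ht]
\centering
\caption{Approximation algorithms for CST on $n$ vertices and $m$ edges}
\label{table:history}
\begin{tabular}{l|c|c|l|l}
\hline\hline
Time & Cost & Length & Reference & Year\\
\hline
$\tilde O(m)$ & $2$ & $1$ & Ravi and Goemans \cite{RG96} & 1996\\
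$m\cdot n^{O(1/\eps)}$ & $1+\eps$ & $1$ & Ravi and Goemans \cite{RG96} & 1996\\
$\tilde O((m/\eps)^{O(1)})$ & $1+\eps$ & $1+\eps$ & \cite{PY00,HCP04} & 2000, 2004\\
$(1/\eps)^{O(1/\eps)}n^4$ & $1+\eps$ & $1$ & Hassin and Levin \cite{HL04} & 2004\\
$\tilde O(m/\eps^{O(1)})$ (randomized) & $1+\eps$ & $1$ & \textbf{This work} & \\
\hline\hline
\end{tabular}
\end{table}

Table~\ref{table:history} lists the main results. Ravi and Goemans \cite{RG96} used Lagrangian relaxation to get a factor of $2$ in nearly linear time, and obtained an approximation scheme by guessing the expensive edges. Hassin and Levin \cite{HL04} removed $1/\eps$ from the exponent of $n$ with matroid intersection. A second line of work \cite{PY00,HCP04} rounds both criteria and applies the matrix-tree theorem, following \cite{BP87}. It is polynomial in $1/\eps$, but the tree may be longer than $L$. These are still the guarantees listed for CST in the recent paper of Doron-Arad, Shachnai and Shmerler \cite{DSS26}, and to our knowledge no FPTAS has been published. Any FPTAS must use more than the matroid axioms, since none exists for matroids given by an oracle \cite{DKS24}.

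With more objectives the picture is similar. The scheme of Grandoni, Ravi, Singh and Zenklusen \cite{GRSZ14} loses nothing in one objective, but has $1/\eps$ in the exponent of $n$. For paths in place of trees, Ashvinkumar \cite{Ash26} recently reached nearly linear time with a loss of $1+\eps$ in every objective. We know of no such bound for trees, even with two objectives and a loss in both.

We obtain an exact budget, polynomial dependence on $1/\eps$ and nearly linear dependence on $m$ in a single algorithm. It is Monte Carlo, and we have not optimized its exponents, which are large.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that, given a feasible CST instance, runs in $\tilde O(m/\eps^{O(1)})$ time and returns a spanning tree $T$ with $\ell(T)\le L$. With probability at least $2/3$, it satisfies $c(T)\le(1+\eps)\opt$.
\end{theorem}

\begin{theorem}\label{thm:pareto}
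Fix $d\ge1$. Given a connected graph with lengths $\ell$ and costs $c_1,\dots,c_d$, a randomized algorithm computes in $\tilde O(m/\eps^{O(1)})$ time a list of spanning trees. With probability at least $2/3$, for every spanning tree $T^\circ$ the list has a tree $T$ with
\[
\ell(T)\le\ell(T^\circ)\qquad\text{and}\qquad c_i(T)\le(1+\eps)c_i(T^\circ)\quad\text{for all } i\in[d].
\]
\end{theorem}

\section{Technical Overview}

\subsection{Problem Statement}
In this overview we take $d=1$ and scale the costs so that the optimal tree $T^*$ costs about $1$. We look for a tree that costs $1+O(\eps)$ and is no longer than $T^*$. Costs may be rounded. Lengths may not.

\subsection{Reduction to Few Edges}
A tree has $n-1$ edges, so rounding all costs requires a grid of width $\eps/n$. This is already too fine for nearly linear time. But suppose we know a forest $F$ that differs from some good tree in only $k$ edges. Then we can pay for all the very cheap edges of $F$ in advance, and round the other edges on a grid that depends only on $k$ and $\eps$. After this step, exchange arguments shrink the graph to a size polynomial in $k/\eps$.

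The natural candidate for $F$ is the minimum spanning forest of the cheap edges under the weights $\ell+\lambda c$. However, the right $\lambda$ depends on the expensive edges of $T^*$, which we do not know. Trying a few values of $\lambda$ is not enough either. Take $q$ pairs of parallel edges in series, where each pair has one edge with $(c,\ell)=(0,1)$ and one with $(c,\ell)=(2/q,0)$. As $\lambda$ passes $q/2$, the cost of the greedy tree jumps from $2$ to $0$, and we never see a tree of cost near $1$.

\paragraph{Smoothing the greedy algorithm.} We give each cheap edge a small random discount, as in the perturbed leader method of Kalai and Vempala \cite{KV05}. For any one choice of the expensive edges, the cost of the greedy completion is then concentrated and changes slowly with $\lambda$. A coarse grid of multipliers therefore contains a good one (Lemma~\ref{lem:anchor}). Lagrangian optimality shows that the resulting tree is no longer than $T^*$, with no error at all.

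\subsection{Trees with Few Edges via Reconstruction}
It remains to find the shortest tree under a budget on small integer costs, in a small graph. The lengths can still be exponentially large. As in \cite{BP87,CGM92}, the feasible trees are the monomials of a sum of polynomially many determinants. Marking each edge with $t^{\ell(e)}$ would give polynomials of exponential degree.

We reveal the lengths one bit at a time \cite{Gab85}. A tree that is more than $n$ above the optimum stays so after the next bit is revealed, so it suffices to keep the $n+1$ lowest layers of the polynomial. Hirai and Ikeda \cite{HI22} use a similar truncation for degrees of noncommutative determinants. Each new layer can be evaluated with polynomially many evaluations of the old ones. Done recursively, this multiplies the running time by a polynomial at every bit.

\paragraph{Rebuilding the layers.} We prevent this growth by learning each layer afresh as a black box. A layer is no longer given as a short sum of determinants, but it inherits every rank bound that such a sum obeys (Lemma~\ref{lem:thin}). We show that these rank bounds suffice for learning (Lemma~\ref{lem:learn}). A layer is a function of a matrix, and we say that a matrix is within distance $r$ of $G$ if all but $r$ of its rows lie in the row space of $G$. For a suitable logarithmic $r$, two facts hold.
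\begin{itemize}
\item The values within distance $r$ of $G$ can be recovered from a table of polynomial size. We interpolate separately in the rows that leave and in the rows that enter.
\item A random value at distance $r+1$ is the only unknown entry of a low-rank matrix whose other entries are at distance at most $r$.
\end{itemize}
Together they let us carry the table from $G$ to a random target, one row at a time. Reconstruction from local equations has precedents in algebraic derandomization, for example \cite{GKSS19}.

\section{Preliminaries}

We write $[n]=\{1,\dots,n\}$, and $f(S)=\sum_{e\in S}f(e)$ for a set $S$ of edges. Graphs may have loops and parallel edges. Input costs and lengths are integers in $[0,W]$. The number $d$ is a constant, and hidden exponents may depend on it. We assume that $1/\eps\ge2$ is an integer. It is enough to reach the ratio $1+O(\eps)$.

\subsection{Greedy Forests}
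Let $S$ be a set of edges sorted by some weight, with ties broken by index. For a set $X$ of edges, $\gr(S\mid X)$ consists of the $e\in S$ whose endpoints are not connected by $X$ and the edges of $S$ that precede $e$. Clearly
\begin{equation}\label{eq:nested}
X\subseteq X'\quad\Longrightarrow\quad\gr(S\mid X')\subseteq\gr(S\mid X).
\end{equation}
If $X$ is a forest and $X\cup S$ spans the graph, then $\gr(S\mid X)$ is a minimum-weight subset of $S$ that completes $X$ to a spanning tree. Kruskal's algorithm finds it in $O(m\log m)$ operations.

\subsection{Determinants}
We write $[A;B]$ for the matrix $A$ placed on top of $B$.

\begin{obs}\label{obs:laplace}
Let $M_{xy}$ be square matrices in which $r$ given rows depend only on $x$, another $r'$ given rows depend only on $y$, and all other rows are constant. Then the matrix $(\det M_{xy})_{x,y}$ has rank at most $\binom{r+r'}{r}$. The same holds for columns.
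\end{obs}
\begin{proof}
If the constant rows are dependent, every determinant is zero. Otherwise a fixed change of basis turns them into unit vectors. This leaves a determinant of order $r+r'$, and its Laplace expansion along the first $r$ rows has $\binom{r+r'}{r}$ terms.
\end{proof}

\section{Summary of Previous Techniques}

\subsection{Known Lemmas}
\begin{lemma}[Brualdi \cite{Bru69}]\label{lem:exchange}
Let $T$ and $S$ be spanning trees.
\begin{enumerate}
\item For every $e\in T\setminus S$ there is $f\in S\setminus T$ such that $T-e+f$ and $S-f+e$ are spanning trees.
\item There is a bijection $\pi:T\setminus S\to S\setminus T$ such that each $T-e+\pi(e)$ is a spanning tree.
\end{enumerate}
\end{lemma}

\begin{lemma}[Gabow and Tarjan \cite{GT84}]\label{lem:gt}
Let the edges be red or green, and let the green edges span the graph. Let $q$ be at most the size of a largest red forest. A shortest spanning tree $S$ among those with exactly $q$ red edges can be found in $O(m\log m)$ operations. Moreover, for some real $\mu$, the tree $S$ has minimum weight among all spanning trees once $\mu$ is subtracted from every red length. If $q$ is as large as possible, this holds for all large $\mu$.
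\end{lemma}
The part about $\mu$ is proved in the appendix.

\begin{lemma}[Efron--Stein; see {\cite[Theorem 3.1]{BLM13}}]\label{lem:es}
Let $h$ be a bounded function of independent variables $\xi_e$, and let $h^{(e)}$ be its value after $\xi_e$ is resampled. Then $\operatorname{Var}h\le\sum_e\E\big[\max(h^{(e)}-h,0)^2\big]$.
\end{lemma}

We also use the Schwartz--Zippel lemma \cite{Sch80}: a nonzero polynomial of degree $\Delta$ over a finite field $\F$ vanishes at a uniform point with probability at most $\Delta/|\F|$.

\subsection{Interpolation of Multilinear Functions}
Let $f:(\F^h)^r\to\F$ be linear in each of its $r$ arguments. Its \emph{$i$-th flattening} is the matrix of its values, with rows indexed by the first $i$ arguments and columns by the others. The next lemma is the standard way to learn multiplicity automata \cite{BBBKV00,KS06}. The appendix proves the version we need.

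\begin{lemma}\label{lem:interp}
Given $h,r,\kappa$, we can sample a list $\cP$ of $(hr\kappa)^{O(1)}$ points of $(\F^h)^r$, each uniformly distributed, with the following property. Fix any $f$ whose flattenings have rank at most $\kappa$. Except with probability $(hr\kappa)^{O(1)}/|\F|$, the list is \emph{good} for $f$: a fixed deterministic algorithm, given the values of $f$ on $\cP$, evaluates $f$ correctly at every point in $(hr\kappa)^{O(1)}$ field operations.
\end{lemma}

\section{Main Algorithm}

\subsection{Reduction to the Sparse Case via Perturbed Greedy Forests}

We reduce Theorem~\ref{thm:pareto} to the following exact problem.

\begin{prob}\label{prob:unary}
We are given a connected graph with lengths $\ell$, a vector $a(e)\in\{0,\dots,D\}^d$ for each edge, and $b\in\{0,\dots,D\}^d$, where $D\ge2$. Find a shortest spanning tree $T$ with $a(T)\le b$, or report that there is none.
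\end{prob}

Our algorithm for small graphs is given in Section~\ref{sec:sparse}.

\begin{lemma}\label{lem:sparse}
Problem~\ref{prob:unary} can be solved with probability at least $9/10$ in $(mD\log W)^{O(1)}$ time.
\end{lemma}

We need two more lemmas. The first makes the graph small.

\begin{lemma}\label{lem:kernel}
In $\tilde O(mD^{O(1)})$ time, Problem~\ref{prob:unary} reduces to an instance with the same $D$, with at most $2dD(D+1)^d$ edges, and with lengths at most $mW+1$.
\end{lemma}

The second finds a forest close to a good tree. In it the costs are nonnegative rationals of $O(\log W)$ bits.

\begin{lemma}\label{lem:anchor}
In $\tilde O(m/\eps^{O(1)})$ time we can sample a list of $(\eps^{-1}\log(mW))^{O(1)}$ forests, and compute an integer $k=(\eps^{-1}\log(2m))^{O(1)}$, such that the following holds. Fix any spanning tree $T^*$ with $c_i(T^*)\le1$ for all $i$. With probability at least $3/4$, there are a forest $F$ in the list and a spanning tree $T$ with
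\[
\ell(T)\le\ell(T^*),\qquad c_i(T)\le1+3\eps\ \text{ for all }i,\qquad|T\setminus F|\le k,\qquad|F\setminus T|\le k.
\]
\end{lemma}

We call $s(e)=\sum_ic_i(e)$ the \emph{size} of $e$.

\begin{proof}[Proof of Theorems~\ref{thm:pareto} and~\ref{thm:main}]
Let $\mathcal C$ be the sequence that starts at $0$, goes from $C$ to $\max(C+1,\lfloor(1+\eps)C\rfloor)$, and stops once it reaches or passes $mW$. It has $O(\eps^{-1}\log(mW))$ terms. Every integer $x\in[0,mW]$ has a term in $[x,(1+\eps)x]$.

Fix a target $(C_1,\dots,C_d)\in\mathcal C^d$. If $C_i=0$, delete the edges with $c_i(e)>0$, and skip the target if the graph becomes disconnected. Otherwise divide $c_i$ by $C_i$. Suppose that some tree now has all costs at most $1$, and let $T^*$ be a shortest one.

Apply Lemma~\ref{lem:anchor}. Put $\gamma=\eps/k$, $\gamma'=\eps^2/(4dk)$ and $D=4/\gamma'$. For each forest $F$ in the list, let $F_0=\{e\in F:s(e)\le\gamma\}$ and define
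\[
a_i(e)=\begin{cases}0&e\in F_0,\\ \min(D,\lceil c_i(e)/\gamma'\rceil)&e\notin F_0,\end{cases}
\qquad b_i=\left\lfloor\frac{1+5\eps-c_i(F_0)}{\gamma'}\right\rfloor<D.
\]
If $b\ge0$, solve this instance of Problem~\ref{prob:unary} by Lemmas~\ref{lem:kernel} and~\ref{lem:sparse}. Keep the answer if it is a spanning tree.

A tree $T'$ with $a(T')\le b$ has no entry $a_i(e)=D$. Hence
\[
c_i(T')\le c_i(F_0)+\gamma'a_i(T')\le1+5\eps.
\]
Conversely, take $F$ and $T$ from Lemma~\ref{lem:anchor}. Since $s(T)\le3d$, we have $|T\setminus F_0|\le k+3d/\gamma\le\eps/\gamma'$. Therefore $\gamma'a_i(T)\le c_i(T\setminus F_0)+\eps$. Also $c_i(F_0)\le c_i(T\cap F_0)+k\gamma=c_i(T\cap F_0)+\eps$. Adding the two bounds gives $a(T)\le b$. So with probability at least $\frac34\cdot\frac9{10}>\frac23$ we find a tree that is no longer than $T^*$ and has all costs at most $1+5\eps$.

We repeat this $O(d\log|\mathcal C|)$ times for each target, so that all targets succeed with probability at least $2/3$. For a tree $T^\circ$, use a target with $c_i(T^\circ)\le C_i\le(1+\eps)c_i(T^\circ)$. This proves Theorem~\ref{thm:pareto} with ratio $(1+\eps)(1+5\eps)$. For Theorem~\ref{thm:main}, take $d=1$, add a shortest spanning tree to the list, and return the cheapest listed tree of length at most $L$.
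\end{proof}

The next proof keeps a few representatives of each cost class, in the spirit of \cite{HL04,DKS23}, and then contracts edges as in \cite{Epp94}.

\begin{proof}[Proof of Lemma~\ref{lem:kernel}]
Add a spanning tree of dummy edges with $a(e)=0$ and length $mW+1$. The new optimum uses a dummy edge exactly when the original instance is infeasible. Let $Z$ be the set of edges with $a(e)=0$. A feasible tree has at most $\kappa=dD$ edges outside $Z$.

For each $v\ne0$ let $E_v=\{e:a(e)=v\}$. Let $q_v$ be the smaller of $\kappa$ and the size of a largest forest in $E_v$. By Lemma~\ref{lem:gt}, compute a shortest spanning tree $S_v\subseteq Z\cup E_v$ with exactly $q_v$ edges in $E_v$. Let $K=\bigcup_v(S_v\cap E_v)$, so that $|K|\le\kappa(D+1)^d$.

We claim that some optimal tree lies in $Z\cup K$. Take an optimal tree $T$ and a class $v$. Let $X=T\setminus(Z\cup E_v)$ and $q=|T\cap E_v|\le\kappa-|X|$. Let $w$ be the length minus $\mu$ on $E_v$, with $\mu$ from Lemma~\ref{lem:gt}. While the current tree has an edge $e$ outside $S_v\cup X$, replace $e$ by the edge $f\in S_v$ given by Lemma~\ref{lem:exchange}(1). Choose $e\in E_v$ whenever possible. Since $S_v-f+e$ is a spanning tree in $Z\cup E_v$, we have $w(f)\le w(e)$. So the weight never increases.

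In the first phase we remove edges of $E_v$, and the number of $E_v$-edges does not increase. From the end of this phase on, all $E_v$-edges of the tree lie in $S_v$, and each step raises their number by $0$ or $1$.
\begin{itemize}
\item If $q_v=\kappa$, the last tree misses only $|X|$ edges of $S_v$. It therefore has at least $\kappa-|X|\ge q$ edges in $E_v$.
\item If $q_v<\kappa$, take $\mu$ larger than every length. Then $e\in E_v$ forces $f\in E_v$, so the first phase keeps the number at $q$.
\end{itemize}
In both cases we pass a tree with exactly $q$ edges in $E_v$, all of them in $S_v$. It has the same vector $a$ as $T$, it is no longer than $T$, and it agrees with $T$ on the other nonzero classes. Treating the classes in turn proves the claim.

Now sort $Z$ by length. Some optimal tree is $X\cup\gr(Z\mid X)$ with $X\subseteq K$. By \eqref{eq:nested}, $\gr(Z\mid K)\subseteq\gr(Z\mid X)\subseteq\gr(Z\mid\emptyset)$. So we may delete all edges outside $K\cup\gr(Z\mid\emptyset)$ and contract $\gr(Z\mid K)$. As $|\gr(Z\mid\emptyset)|-|\gr(Z\mid K)|\le|K|$, at most $2|K|$ edges remain.
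\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:anchor}]
Set
\[
\rho=\frac{\eps}{4000d^2},\quad J=\frac1\rho\Big\lceil\log_2\frac m\rho\Big\rceil,\quad\beta=\frac{\eps}{4dJ},\quad\delta=\frac{\eps^2}{250000\,d^3J^2},\quad k=\frac d\delta.
\]

\paragraph{The algorithm.}
Let $S$ be the set of edges of size at most $\delta$. For each $e\in S$, independently draw $\xi_e\in\{0,\dots,J\}$ with $\Pr[\xi_e\ge j]=(1-\rho)^j$ for $0\le j\le J$. Define
\[
\tc_i(e)=c_i(e)-\beta\xi_es(e),\qquad w_\lambda(e)=\ell(e)+\lambda\cdot\tc(e)\quad(\lambda\in\mathbb R^d).
\]
Note that $\tc_i(e)\le c_i(e)$, that $|\tc_i(e)|\le s(e)$, and that $\sum_i\tc_i(e)\ge s(e)/2$.

Our grid contains, for each power of two $P\in[1/4,(mW+1)/\eps]$, all $\lambda\in[0,2P]^d$ whose coordinates are multiples of $\beta P/(4d)$. For each grid point we output $F_\lambda=\gr(S\mid\emptyset)$ under the weights $w_\lambda$. The time and the length of the list are as claimed.

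\paragraph{The right multiplier.}
Let $X=T^*\setminus S$ and $Y^*=T^*\cap S$. Since $s(T^*)\le d$, we have $|X|\le k$. A \emph{completion} is a set $Y\subseteq S$ such that $X\cup Y$ is a spanning tree. Let $Y_\lambda=\gr(S\mid X)$ under $w_\lambda$, and let $h(\lambda)=w_\lambda(Y_\lambda)$. Put $z_i=c_i(Y^*)+\eps$ and
\[
g(\lambda)=\E\,h(\lambda)-\lambda\cdot z\qquad\text{on the region where }\lambda_i\ge\lambda_0:=\frac1{4d}\text{ for all }i.
\]
Comparing with $Y^*$ gives $g(\lambda)\le mW-\eps\|\lambda\|_1$. Also $g(\lambda_0,\dots,\lambda_0)\ge-1$, because $h\ge0$ at this point. So the continuous function $g$ has a maximizer $\lambda^*$, and $1/4\le\|\lambda^*\|_1\le(mW+1)/\eps$. This point does not depend on the sample $\xi$.

Write $w=w_{\lambda^*}$, $Y=Y_{\lambda^*}$ and $\sigma=\beta\|\lambda^*\|_1$. Raising $\xi_e$ by one lowers $w(e)$ by $\sigma s(e)$.

\paragraph{Fragile edges.}
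Suppose $e\in Y$, $f\notin Y$, and $Y-e+f$ is a completion. Then $w(f)-w(e)\ge0$. We call $e$ \emph{fragile} if $w(f)-w(e)<\sigma s(e)$ for some such $f$. We call $f$ \emph{fragile} if $w(f)-w(e)<\sigma s(f)$ for some such $e$. Let $\Phi$ be the total size of the fragile edges.

Fix an edge $e$ and the noise of all other edges, and let $\xi_e$ range over all integers. There is a threshold $\tau$, possibly infinite, such that $e\in Y$ exactly when $\xi_e\ge\tau$. If $e\in Y$ is fragile, then after lowering $\xi_e$ by one no optimal completion contains $e$. If $e\notin Y$ is fragile, then after raising $\xi_e$ by one every optimal completion contains $e$. So a fragile edge has $\xi_e\in\{\tau-1,\tau\}$.

For $j<J$ we have $\Pr[\xi_e=j]\le\rho\Pr[\xi_e\ge j]\le2\rho\Pr[\xi_e\ge j+1]$, and $\Pr[\xi_e=J]\le\rho/m$. Hence $e$ is fragile with probability at most $3\rho\Pr[e\in Y]+\rho/m$. Summing over the edges,
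\begin{equation}\label{eq:fragile}
\E\,\Phi\le3\rho\,\E\,s(Y)+\rho.
\end{equation}

\paragraph{Stability.}
Let $Y'$ be any completion. Pair the edges of $Y\setminus Y'$ with those of $Y'\setminus Y$ by Lemma~\ref{lem:exchange}(2). Each pair contributes a nonnegative amount to $w(Y')-w(Y)$. It contributes at least $\sigma$ times the size of its larger edge, unless that edge is fragile. Thus
\[
w(Y')-w(Y)\ge\sigma\big(s(Y\triangle Y')/2-\Phi\big).
\]
Now let $\|u\|_1\le\sigma/4$ and $Y'=Y_{\lambda^*+u}$. Optimality of $Y'$ gives $w(Y')-w(Y)\le u\cdot(\tc(Y)-\tc(Y'))\le\frac\sigma4s(Y\triangle Y')$. Combining the two inequalities,
\begin{equation}\label{eq:stable}
s(Y\triangle Y_{\lambda^*+u})\le4\Phi.
\end{equation}
Since $h(\lambda^*+u)=w(Y')+u\cdot\tc(Y')$ and $w(Y')\ge w(Y)$, it follows that
\begin{equation}\label{eq:smooth}
0\le h(\lambda^*)+u\cdot\tc(Y)-h(\lambda^*+u)\le4\|u\|_1\Phi.
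\end{equation}

\paragraph{The expected costs.}
Take expectations in \eqref{eq:smooth}, with $u$ a small positive or negative multiple of the $i$-th unit vector. As $\lambda^*$ maximizes $g$, we get
\begin{equation}\label{eq:mean}
\E\,\tc_i(Y)\le z_i+4\E\,\Phi\ \text{ for all }i,\qquad\E\,\tc_i(Y)\ge z_i-4\E\,\Phi\ \text{ if }\lambda_i^*>\lambda_0.
\end{equation}
Summing the upper bounds and using \eqref{eq:fragile} gives $\frac12\E\,s(Y)\le2d+4d(3\rho\,\E\,s(Y)+\rho)$. Hence
\[
\E\,s(Y)\le9d\qquad\text{and}\qquad\E\,\Phi\le28d\rho.
\]

\paragraph{Concentration.}
Let $u_i$ be $\sigma/4$ times the $i$-th unit vector, and let $\lambda\in\{\lambda^*,\lambda^*+u_i\}$. By \eqref{eq:stable}, $\E\,s(Y_\lambda)\le12d$. Resampling $\xi_e$ can increase $h(\lambda)$ only if $e\in Y_\lambda$, and then by at most $2\sigma Js(e)$. Lemma~\ref{lem:es} gives $\operatorname{Var}h(\lambda)\le48d\sigma^2J^2\delta$.

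So the quotient $\Delta_i=(h(\lambda^*+u_i)-h(\lambda^*))/(\sigma/4)$ has standard deviation at most $56J\sqrt{d\delta}$. By \eqref{eq:smooth}, $0\le\tc_i(Y)-\Delta_i\le4\Phi$. Therefore
\[
\E\,\big|\tc_i(Y)-\E\,\tc_i(Y)\big|\le56J\sqrt{d\delta}+8\E\,\Phi.
\]

\paragraph{The grid point.}
Choose the power of two $P$ with $P\le\|\lambda^*\|_1<2P$, and round $\lambda^*$ down to a grid point $\lambda$. Then $0\le\lambda\le\lambda^*$ and $\|\lambda-\lambda^*\|_1\le\sigma/4$. By \eqref{eq:stable} and the previous bound,
\[
\sum_i\Big(\E\,\big|\tc_i(Y_\lambda)-\E\,\tc_i(Y)\big|+4\E\,\Phi\Big)\le d\big(56J\sqrt{d\delta}+16\E\,\Phi\big)\le\eps/4.
\]
By Markov's inequality and \eqref{eq:mean}, with probability at least $3/4$ we have
\[
\tc_i(Y_\lambda)\le c_i(Y^*)+2\eps\ \text{ for all }i,\qquad\tc_i(Y_\lambda)\ge c_i(Y^*)\ \text{ if }\lambda_i^*>\lambda_0.
\]
Assume this event, and let $T=X\cup Y_\lambda$. Then $s(Y_\lambda)\le2\sum_i\tc_i(Y_\lambda)\le4d$. So $c_i(Y_\lambda)-\tc_i(Y_\lambda)\le4d\beta J=\eps$, and $c_i(T)\le1+3\eps$.

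For the length, optimality of $Y_\lambda$ gives
\[
\ell(Y_\lambda)-\ell(Y^*)\le\sum_i\lambda_i\big(\tc_i(Y^*)-\tc_i(Y_\lambda)\big).
\]
A term with $\lambda^*_i>\lambda_0$ is at most $0$. Any other term is at most $\lambda_0(1+\eps)$. The sum is thus less than $1$. Lengths are integers, so $\ell(T)\le\ell(T^*)$.

Finally, $Y_\lambda\subseteq F_\lambda$ by \eqref{eq:nested}. Hence $T\setminus F_\lambda=X$, and $|F_\lambda\setminus T|\le|X|\le k$ because $|F_\lambda|\le|T|$.
\end{proof}

\subsection{An Exact Algorithm for the Sparse Case via Reconstruction}\label{sec:sparse}

\subsubsection{Definitions}
In this subsection $\F$ is a prime field, and $B$ ranges over the $n$-element subsets of $[m]$. For $G\in\F^{n\times m}$, let $G[B]$ be the submatrix with columns $B$. For an $m\times n$ matrix $P$, let $P[B]$ be the submatrix with rows $B$. A \emph{form} is a polynomial
\[
\Psi(G)=\sum_B\psi_B\det G[B].
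\]
It is multilinear and alternating in the rows of $G$, and it is zero only if all $\psi_B$ are zero. By the Cauchy--Binet formula, $\det(GP)$ is the form with coefficients $\det P[B]$.

\begin{definition}[$R$-thinness]
A form $\Psi$ over $\F$ is \emph{$R$-thin} if the following holds for every family of points $G_{xy}\in\F^{n\times m}$ and every $\kappa$. If the matrix $(\det(G_{xy}P))_{x,y}$ has rank at most $\kappa$ for every $P$ over every extension field of $\F$, then $(\Psi(G_{xy}))_{x,y}$ has rank at most $R\kappa$.
\end{definition}

Suppose we are given $P_1,\dots,P_N\in\F^{m\times n}$ and $\alpha_1,\dots,\alpha_N\in\F$. Put
\begin{equation}\label{eq:q}
q_B=\sum_{i=1}^N\alpha_i\det P_i[B].
\end{equation}
Assume that some $q_B$ is nonzero. For $\ell:[m]\to\N$, let $\mu(\ell)=\min\{\ell(B):q_B\ne0\}$. The \emph{$a$-th layer} of $\ell$ is the form
\[
\Psi_{\ell,a}(G)=\sum_{B:\ \ell(B)=\mu(\ell)+a}q_B\det G[B].
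\]

\subsubsection{Roadmap}
We first show that low layers are thin, however large the lengths are.

\begin{lemma}\label{lem:thin}
The layer $\Psi_{\ell,a}$ is $(a+1)N$-thin.
\end{lemma}

We then show that a thin form can be learned.

\begin{lemma}\label{lem:learn}
Let $R\ge1$, $j=\lfloor\log_{3/2}R\rfloor+1$ and $m\ge n\ge2j$. There are a randomized algorithm \textsc{Build} and a deterministic algorithm \textsc{Eval}, each using $(mR)^{O(1)}$ field operations, with the following properties for every $R$-thin form $\Psi$.
\begin{enumerate}
\item \textsc{Build} queries $\Psi$ and outputs a data structure. Its query points depend only on its coins, and each of them is uniformly distributed.
\item Suppose the queries are answered correctly, and let $G'$ be uniform and independent of these coins. Given only the data structure and $G'$, \textsc{Eval} returns $\Psi(G')$ except with probability $(mR)^{O(1)}/|\F|$.
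\end{enumerate}
\end{lemma}

These two lemmas give Lemma~\ref{lem:sparse}.

\begin{proof}[Proof of Lemma~\ref{lem:sparse}]
Let the graph have $n+1$ vertices and edge set $[m]$. Replace $\ell(e)$ by $2^m\ell(e)+2^{e-1}$. The lowest $m$ bits of the optimal length now spell out an optimal tree, so it suffices to compute this length. Let $K=O(m+\log W)$ be such that all lengths are below $2^K$. Let $N=(mD+1)^d$, and let $|\F|$ be a prime that is a sufficiently large polynomial in $m$, $N$ and $K$.

\paragraph{Encoding the feasible trees.}
Let $P$ be the signed edge--vertex incidence matrix with one vertex removed. Then $\det P[B]=\pm1$ if $B$ is a spanning tree, and $\det P[B]=0$ otherwise. Put $\hat a(e)=\sum_ia_i(e)(mD+1)^{i-1}$. The integer $\hat a(B)$ is less than $N$ and determines $a(B)$.

Choose distinct nonzero $y_1,\dots,y_N\in\F$, and let $P_i=\operatorname{diag}(y_i^{\hat a(e)})P$. By solving a Vandermonde system, choose $\alpha$ so that for $0\le x<N$ the sum $\sum_i\alpha_iy_i^x$ is $1$ if $x$ encodes a vector that is at most $b$, and $0$ otherwise. In \eqref{eq:q}, $q_B\ne0$ now holds exactly when $B$ is a feasible tree. One random evaluation of $\sum_i\alpha_i\det(GP_i)$ tests whether there is such a tree. Assume there is. We have to compute $\mu(\ell)$.

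Replace every $P_i$ by its direct sum with a common identity matrix, and give the new elements length $0$. This preserves $\mu(\ell)$ and lets us assume $n\ge\max(N,64)$. With $R=(n+1)N\le n(n+1)$, we then have $n\ge2j$ in Lemma~\ref{lem:learn}. By Lemma~\ref{lem:thin}, the layers $0,\dots,n$ of any length function are $R$-thin.

\paragraph{Scaling.}
Let $\ell_s=\lfloor\ell/2^s\rfloor$. For $s=K,K-1,\dots,0$ we compute $\mu(\ell_s)$, and we run \textsc{Build} with fresh coins on each of $\Psi_{\ell_s,0},\dots,\Psi_{\ell_s,n}$. For $s=K$ all lengths are zero. The layer $0$ is then $\sum_i\alpha_i\det(GP_i)$ and the other layers vanish, so we can answer the queries directly.

To go from $s$ to $s-1$, write $\ell_{s-1}=2\ell_s+\chi$ with $\chi\in\{0,1\}^m$. The number $\nu=\mu(\ell_{s-1})-2\mu(\ell_s)$ lies in $\{0,\dots,n\}$. For $0\le v\le2n$ define
\[
\Theta_v(G)=\sum_{B:\ \ell_{s-1}(B)=2\mu(\ell_s)+v}q_B\det G[B]
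=\sum_{\substack{a,u\ge0\\2a+u=v}}[x^u]\ \Psi_{\ell_s,a}\big(G\operatorname{diag}(x^{\chi(e)})\big),
\]
where $[x^u]$ takes the coefficient of $x^u$. Only layers $a\le n$ occur, and each polynomial in $x$ has degree at most $n$. So we can find all $\Theta_v(G)$ by interpolation at $n+1$ fixed nonzero values of $x$. This takes $(n+1)^2$ calls to \textsc{Eval} on the structures of level $s$.

The number $\nu$ is the least $v$ with $\Theta_v\ne0$, and we find it by evaluating at one uniform $G$. The new layers are $\Psi_{\ell_{s-1},a}=\Theta_{\nu+a}$ for $0\le a\le n$. Since $\nu+a\le2n$, we can answer every query of level $s-1$. We then discard the structures of level $s$. Each of the $K+1$ levels takes polynomial time.

\paragraph{Error probability.}
Consider the ideal run with the same coins, in which every $\nu$ and every answer to a query is correct. If $G$ is uniform and $x\ne0$, then $G\operatorname{diag}(x^{\chi(e)})$ is uniform. So every call to \textsc{Eval} on level $s$ is at a uniform point that is independent of the coins of level $s$. By Lemma~\ref{lem:learn} and the Schwartz--Zippel lemma, the probability that some call or zero test fails in the ideal run is $(mNK)^{O(1)}/|\F|\le1/10$. If none fails, the real run equals the ideal one.
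\end{proof}

\subsubsection{Proof of Lemmas~\ref{lem:thin} and~\ref{lem:learn}}

\begin{proof}[Proof of Lemma~\ref{lem:thin}]
For an indeterminate $t$, the Cauchy--Binet formula gives
\[
\sum_{u\ge0}t^u\Psi_{\ell,u}(G)=t^{-\mu(\ell)}\sum_{i=1}^N\alpha_i\det\big(G\operatorname{diag}(t^{\ell(e)})P_i\big).
\]
Take $G_{xy}$ and $\kappa$ as in the definition of thinness, and let $M$ be the matrix of values of this expression. The left side shows that $M$ has entries in $\F[t]$. The right side shows that it has rank at most $N\kappa$ over $\F(t)$.

As $\F[t]$ is a principal ideal domain, the columns of $M$ generate a free module of rank at most $N\kappa$. So $M=M'M''$ for polynomial matrices with inner dimension at most $N\kappa$. The coefficient of $t^a$ in $M$ is a sum of $a+1$ products of coefficient matrices of $M'$ and $M''$. Its rank is at most $(a+1)N\kappa$.
\end{proof}

Lemma~\ref{lem:learn} needs one more ingredient. Fix an $R$-thin form $\Psi$ and the number $j$ from that lemma. We may assume $|\F|\ge5$. We have
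\begin{equation}\label{eq:binom}
\binom{3j}{j}\Big/\binom{2j}{j}=\prod_{i=1}^j\frac{2j+i}{j+i}\ge(3/2)^j>R.
\end{equation}

\begin{lemma}\label{lem:complete}
Let $[H;X;Z]$ be a uniformly random matrix with $m$ columns, where $H$ has $n-2j$ rows and $X$ and $Z$ have $2j$ rows each. Except with probability $4j/|\F|$, we can compute $\Psi([H;Z])$ in $2^{O(j)}$ field operations from $2^{O(j)}$ values $\Psi([H;Z'])$. Each $Z'$ is a prescribed list of $2j$ rows of $[X;Z]$ that includes a row of $X$.
\end{lemma}
\begin{proof}
Split $Z=[Z_1;Z_2]$ into two halves. Let $M$ be the matrix whose rows are indexed by the sets $I$ of $j$ rows of $[X;Z_1]$, whose columns are indexed by the sets $I'$ of $j$ rows of $[X;Z_2]$, and whose entries are $\Psi([H;I;I'])$. Put the indices $Z_1$ and $Z_2$ last. Then
\[
M=\begin{pmatrix}A&p\\p'&\Psi([H;Z])\end{pmatrix},
\]
and every entry except the last involves a row of $X$.

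We claim that the last row of $M$ is a combination of the other rows, except with probability $2j/|\F|$. The distribution does not change if we write $[X;Z_1]=S^{-1}Y$, where $Y$ is uniform, $S$ is uniform in $\mathrm{GL}_{3j}(\F)$, and $H,Y,S$ are independent. Fix $H$ and $Y$. Consider the matrix $(\Psi([H;Y_I;V]))_{I,V}$, where $Y_I$ consists of the rows of $Y$ in a $j$-set $I$, and $V$ ranges over $\F^{j\times m}$. By Observation~\ref{obs:laplace} and thinness, its rank is at most $R\binom{2j}{j}$. By \eqref{eq:binom} this is less than its number of rows. So there is a nonzero vector $\theta$, depending only on $H$ and $Y$, with
\[
\sum_I\theta_I\Psi([H;Y_I;V])=0\quad\text{for all }V.
\]
Substitute $Y=S[X;Z_1]$ and expand. We get a linear relation among the rows of $M$, in which the last row has coefficient $\sum_I\theta_I\det S[I,I_0]$. Here $I_0$ is the set of the last $j$ indices. This coefficient is a nonzero polynomial of degree $j$ in $S$. A uniform matrix is invertible with probability at least $1/2$, so the coefficient vanishes with probability at most $2j/|\F|$. This proves the claim. By symmetry, the same holds for the last column.

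Suppose both hold. Then $xA=p'$ has a solution, and there is a vector $y$ with $p=Ay$ and $\Psi([H;Z])=p'y$. For every solution $x$ we get $xp=xAy=p'y=\Psi([H;Z])$. So we solve for $x$ and return $xp$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:learn}]
Let $r=2j-1<n$. Note that $2^j=R^{O(1)}$ for $R\ge2$.

\paragraph{The values near a point.}
For $G\in\F^{n\times m}$, $U\in\F^{n\times r}$ and $V\in\F^{r\times m}$, define
\[
\Psi_G(U,V)=\sum_B\psi_B\det\begin{pmatrix}G[B]&U\\V[B]&0\end{pmatrix}.
\]
This is multilinear in the columns of $U$ and in the rows of $V$. It is zero if $U$ has rank less than $r$. Otherwise choose $T\in\mathrm{SL}_n(\F)$, depending only on $U$, with $TU=[0;I_r]$. Let $A$ consist of the first $n-r$ rows of $T$. Multiplying the first block row by $T$ and swapping two blocks of $r$ rows shows that
\begin{equation}\label{eq:border}
\Psi_G(U,V)=-\Psi([AG;V]).
\end{equation}
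Conversely, every $A\in\F^{(n-r)\times n}$ of full rank extends to some $T\in\mathrm{SL}_n(\F)$. Then \eqref{eq:border} holds with $U=U_A:=T^{-1}[0;I_r]$, which depends only on $A$.

In particular, $\Psi_G(U,V)$ is the value of $\Psi$ at a point that depends only on $G,U,V$. For the form $\det(GP)$, this value is $\det\left(\begin{smallmatrix}GP&U\\VP&0\end{smallmatrix}\right)$. By Observation~\ref{obs:laplace} and thinness, all flattenings of $\Psi_G(\cdot,V)$ and of $\Psi_G(U,\cdot)$ have rank at most $R2^r$.

\paragraph{Tables.}
Apply Lemma~\ref{lem:interp} with $\kappa=R2^r$ to sample a list $\cP_1$ of matrices $U$ and, independently, a list $\cP_2$ of matrices $V$. The \emph{table at $G$} holds $\Psi_G(U,V)$ for all $(U,V)\in\cP_1\times\cP_2$.

From the table we compute $\Psi_G(U',V')$ for other arguments in two stages. First we interpolate in $U$ to get $\Psi_G(U',V)$ for each $V\in\cP_2$. Then we interpolate in $V$. The result is correct for \emph{all} $V'$, provided that
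\begin{enumerate}
\item[(a)] $\cP_1$ is good for $\Psi_G(\cdot,V)$ for every $V\in\cP_2$, and
\item[(b)] $\cP_2$ is good for $\Psi_G(U',\cdot)$.
\end{enumerate}

\textsc{Build} samples $\cP_1$, $\cP_2$ and an independent uniform matrix $G_0$. It stores them with the table at $G_0$. By \eqref{eq:border}, an entry needs at most one query, at $[AG_0;V]$. Given $\cP_1$, this point is uniform.

\paragraph{Moving the table.}
Given $G'$, let $G_i$ have its first $i$ rows from $G'$ and the rest from $G_0$. \textsc{Eval} computes the table at $G_i$ from the table at $G_{i-1}$, for $i=1,\dots,n$.

Consider an entry $(U,V)$ where $U$ has full rank; the other entries are zero. Up to sign it equals $\Psi([AG_i;V])$. If column $i$ of $A$ is zero, then $AG_i=AG_{i-1}$ and we copy the old entry. Otherwise, row operations of determinant one bring $A$ to the form $[A';a']$, where column $i$ of $A'$ is zero and the last row $a'$ has $a'_i\ne0$. The matrix $A'$ has $n-2j$ independent rows. Extend it to an invertible matrix $[A';A'']$, and put
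\[
H=A'G_{i-1}=A'G_i,\qquad X=A''G_{i-1},\qquad Z=[a'G_i;V].
\]
We need $\Psi([H;Z])$. Let $g'_i$ be row $i$ of $G'$. The matrix $[H;X;Z]$ is the image of $[G_{i-1};g'_i;V]$ under an invertible linear map that depends only on $U$ and $i$. The matrix $[G_{i-1};g'_i;V]$ is uniform and independent of $U$. So $[H;X;Z]$ is uniform, and Lemma~\ref{lem:complete} applies.

Each value that Lemma~\ref{lem:complete} asks for involves $H$ and a row of $X$. Up to sign it is therefore $\Psi([\bar AG_{i-1};V'])$, where $\bar A$ consists of $A'$ and one row of $A''$, and $V'$ has $r$ rows. By \eqref{eq:border} this is $-\Psi_{G_{i-1}}(U_{\bar A},V')$, which we get from the old table.

At the end we reach $G_n=G'$. We read off $\Psi(G')$ from \eqref{eq:border}, with $A=(I_{n-r}\ \ 0)$ and with $V$ the last $r$ rows of $G'$.

\paragraph{Error probability.}
We use Lemma~\ref{lem:complete} and conditions (a) and (b) a total of $(mR)^{O(1)}$ times. In (a), the function depends only on $G_i$ and $\cP_2$, so it is independent of $\cP_1$. In (b), every $U'$ that we use is determined by $\cP_1$, so the function is independent of $\cP_2$. Hence each use fails with probability $(mR)^{O(1)}/|\F|$. If none fails, all tables are correct by induction on $i$.
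\end{proof}

\section{Open Problems}
Several questions about CST and its relatives remain.
\begin{itemize}
\item Is there a deterministic FPTAS? The main obstacle in our approach is the random starting point $G_0$ in Lemma~\ref{lem:learn}.
\item Can the two parameters be separated, giving time $\tilde O(m+\eps^{-O(1)})$? Our algorithm computes a spanning forest from scratch at every grid point.
\item Does budgeted matching \cite{BBGS11} have an FPTAS? Its generating polynomial also comes from determinants, but our reconstruction mixes the rows of $G$ freely, and the second constraint on a matching does not allow this.
\end{itemize}

\appendix

\section{Proof of the Second Part of Lemma~\ref{lem:gt}}
Let $\varphi(q)$ be the least length of a spanning tree with $q$ red edges. Take a segment of the lower convex hull of the points $(q,\varphi(q))$, and let $\mu$ be its slope. The trees at its two ends both have minimum weight once $\mu$ is subtracted from the red lengths. By Lemma~\ref{lem:exchange}(1), they are joined by single exchanges through trees of minimum weight. Each exchange changes the number of red edges by at most one. So $(q,\varphi(q))$ lies on the segment for every integer $q$ between its ends. Thus every such point lies on the hull and has a supporting slope. At the rightmost point, every large slope is supporting. \qed

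\section{Proof of Lemma~\ref{lem:interp}}
For each $i=0,\dots,r$, sample $\kappa$ uniform prefixes $p_{i,x}\in(\F^h)^i$ and $\kappa$ uniform suffixes $s_{i,y}\in(\F^h)^{r-i}$. Also sample uniform vectors $b_1,\dots,b_h\in\F^h$. All choices are independent. The list $\cP$ consists of all points $(p_{i,x},s_{i,y})$ and $(p_{i-1,x},b_z,s_{i,y})$.

Suppose that the $b_z$ form a basis, and that each matrix $M_i=(f(p_{i,x},s_{i,y}))_{x,y}$ has the same rank as the $i$-th flattening. Each of these conditions follows from the nonvanishing of a nonzero polynomial of degree at most $h+r\kappa$ in the samples. So they all hold except with probability $(r+2)(h+r\kappa)/|\F|$. In that case the rows $p_{i,x}$ span the row space of the $i$-th flattening, and a vector in this space is determined by its entries in the columns $s_{i,y}$.

To evaluate $f(v_1,\dots,v_r)$, we maintain coefficients $\gamma_{i,x}$ with
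\[
f(v_1,\dots,v_i,\cdot)=\sum_x\gamma_{i,x}f(p_{i,x},\cdot).
\]
For $i=0$ the prefixes are empty, and we take $(1,0,\dots,0)$. Given the coefficients for $i-1$, we expand $v_i$ in the basis $b_z$ and compute from the stored values
\[
f(v_1,\dots,v_i,s_{i,y})=\sum_x\gamma_{i-1,x}f(p_{i-1,x},v_i,s_{i,y})\quad\text{for all }y.
\]
We then write this vector as a combination of the rows of $M_i$. By the previous paragraph a solution exists, and every solution is a valid choice of $\gamma_{i,x}$. For $i=r$ the suffixes are empty, and we have computed $f(v_1,\dots,v_r)$. \qed

\end{document}
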